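# Decay of correlations above the Kosterlitz–Thouless threshold in 2D quantum systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional lattice systems of quantum spins or fermions, with an arbitrary translation-invariant finite-range interaction and a U(1) symmetry. We prove that all charged correlations decay faster than any power as soon as the temperature exceeds $\pi/2$ times the Drude weight. This is the constant predicted by Kosterlitz–Thouless theory. We deduce upper bounds on the critical temperatures of the XXZ, Hubbard and $t$-$J$ models that hold for every strength of the interactions.

## 1. Introduction

Continuous symmetries are not broken in two dimensions at positive temperature [MW, FP]. McBryan and Spencer showed that correlations of the classical rotor model are bounded by a power law [MS]. Koma and Tasaki did the same for the Hubbard model [KoT], and Benassi, Fröhlich and Ueltschi for general quantum systems with a U(1) symmetry [BFU]. These bounds account for spin waves. They give a finite exponent at every temperature, so they do not say where algebraic decay ends.

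According to Kosterlitz and Thouless, it ends because of vortices [KT]. At stiffness $\Upsilon$, a vortex in a region of size $R$ has energy $\pi\Upsilon\log R$ and entropy $2\log R$. Algebraic order should therefore be impossible when $\beta\Upsilon<2/\pi$, and equality should hold at the transition [NK]. This criterion underlies the usual upper bounds on the critical temperature of two-dimensional superconductors [EK, PTR, HVR]. Those works bound the stiffness and take the criterion as an input; see [HCKB] for a discussion of such bounds.

The rigorous results that we know of concern particular classical models. Fröhlich and Spencer proved that the transition exists [FS]. Lammers obtained a universal, non-sharp gap for height functions with correlation inequalities [Lam]. The critical constants of the nearest-neighbour XY model and of discrete Gaussian models were identified recently [OAI]. These proofs rely on dual positive measures, which are not available for general quantum systems.

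We prove the criterion, with the constant $2/\pi$, for general quantum lattice systems. No positivity, small parameter or uniqueness of the Gibbs state is assumed. The stiffness is measured by the Drude weight, which is at most the expectation of the diamagnetic term. One consequence is that the $t$-$J$ model with hole density $\delta$ has no algebraic superconducting order above the temperature $\pi|t|\delta$, whatever $J$ may be. Another is that a quantum system with algebraic order has a Drude weight of at least $2/(\pi\beta)$.

The proof replaces the entropy of a vortex by the information that measurements can extract about its position. This information is bounded by the energy of the vortex. We show that if slow twists had a cost that no local relaxation can remove, then vortices could be located at almost every scale, which would yield too much information. Several ingredients are borrowed. Bounding the relative entropy of a rotated state by an energy goes back to [FP]. Minimizing over local correctors follows the non-gradient method [Var]. Running a local detailed-balance dynamics for a very long time, as a substitute for a conditional expectation, is an idea of Chen and Rouzé [CR].

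Sections 2–4 state the results for explicit models. Section 5 contains the general theorem and its proof, and Section 6 the applications.

Two questions remain open. We obtain decay faster than any power, not exponential decay. And for electrons we do not use the half-quantum vortices of the charge alone, so our bound for the dilute Hubbard model is twice the one proposed in [HVR].

## 2. Quantum spin systems

Throughout, the lattice is $\mathbb Z^2$, $\Lambda_r=[-r,r]^2$, and Gibbs states are infinite-volume KMS states at inverse temperature $\beta$. We write $\mathcal G$ for the set of translation-invariant Gibbs states. A local operator $A$ has **rapidly decaying correlations** if for every $n$ there is $C$ such that
$$|\omega(AB)|\le C\,\|B\|\,r^{-n}$$
for every Gibbs state $\omega$, every $r\ge1$, and every $B$ supported outside $\Lambda_r$.

Consider spins of size $s$ with hamiltonian
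$$H=-J\sum_{\langle x,y\rangle}k_{xy}+V,\qquad k_{xy}=\mathcal S^1_x\mathcal S^1_y+\mathcal S^2_x\mathcal S^2_y .$$
Here $V$ is any translation-invariant finite-range interaction involving only the $\mathcal S^3_x$. This includes the XXZ model in a field.

**Theorem 2.1.** *The operators $\mathcal S_0^\pm$ have rapidly decaying correlations if*
$$\tfrac12\beta\sup_{\omega\in\mathcal G}\omega(Jk_{0e_1}+Jk_{0e_2})<\tfrac2\pi .$$
*For $s=\frac12$ this holds, for every $V$, when $\beta^{-1}>\frac{\pi\sqrt6}{16}|J|\approx0.481|J|$.*

Simulations place the transition of the spin-$\frac12$ XY model at $0.343|J|$ [HK].

## 3. The Hubbard model

Let
$$H=-t\sum_{\langle x,y\rangle,\sigma}\big(c^\dagger_{\sigma,x}c_{\sigma,y}+c^\dagger_{\sigma,y}c_{\sigma,x}\big)+V .$$
Now $V$ is any translation-invariant finite-range interaction involving only the occupation numbers, chemical potential included. Put $\rho=\sup_{\omega\in\mathcal G}\omega(n_{\uparrow,0})$.

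**Theorem 3.1.** *Suppose that*
$$\beta^{-1}>|t|\min\big(\tfrac2\pi,\ \pi\rho\big).$$
*Then every local operator that changes the number of up spins by a nonzero amount has rapidly decaying correlations. This applies to singlet Cooper pairs of any symmetry and to $c^\dagger_{\uparrow,0}c_{\downarrow,0}$.*

For a dilute unpolarized gas, $\pi|t|\rho$ is a quarter of the Fermi energy.

## 4. The $t$-$J$ model

Each site is now empty or singly occupied. With $\tilde c$ the projected fermion operators,
$$H=-t\sum_{\langle x,y\rangle,\sigma}\big(\tilde c^\dagger_{\sigma,x}\tilde c_{\sigma,y}+\tilde c^\dagger_{\sigma,y}\tilde c_{\sigma,x}\big)+J\sum_{\langle x,y\rangle}\big(\vec{\mathcal S}_x\cdot\vec{\mathcal S}_y-\tfrac14n_xn_y\big)-\mu\sum_xn_x .$$
Let $\delta=\sup_{\omega\in\mathcal G}\omega(1-n_0)$ be the density of holes.

**Theorem 4.1.** *If $\beta^{-1}>\pi|t|\delta$, then every local operator that changes the number of particles by a nonzero amount has rapidly decaying correlations.*

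## 5. General systems with U(1) symmetry

### 5.1. Setting and main theorem

Each site carries a copy of a matrix algebra, which is $\mathbb Z_2$-graded for fermions. Even elements commute with all elements of disjoint support. We write $A_x$ for the translate of $A$ by $x$.

Let $S$ be an even self-adjoint operator at the origin, with integer spectrum. An operator $A$ has *charge* $q$ if $\sum_x[S_x,A]=qA$. It is *neutral* if it is even and has charge $0$. The hamiltonian is $H=\sum_xh_x$, with $h$ local, self-adjoint and neutral. Its dynamics is $\tau_t$.

Given local, self-adjoint, neutral operators $G=(G^1,G^2)$, define for neutral $A$
$$\partial_\mu A=i\sum_x[x_\mu S_x+G^\mu_x,A].$$
Let $D^G_\omega$ be the symmetric matrix with $p\cdot D^G_\omega p=\omega\big((p\cdot\partial)^2h\big)$, and set
$$\Upsilon=\inf_{G,\mathsf Q}\ \sup_{\omega\in\mathcal G}\ \tfrac12\operatorname{tr}\big(\mathsf QD^G_\omega\big).$$
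Here $\mathsf Q$ ranges over positive $2\times2$ matrices of determinant one.

The matrix $D^0_\omega$ is the diamagnetic term, that is, the total weight in the optical sum rule. Minimizing over $G$ subtracts the weight at nonzero frequencies and leaves the Drude weight. Minimizing over $\mathsf Q$ takes the geometric mean over directions. The proof uses only the definition.

**Theorem 5.1.** *If $\beta\Upsilon<2/\pi$, then every local operator of nonzero charge has rapidly decaying correlations.*

### 5.2. Preliminaries

We absorb $\beta$ into $h$. We may assume that $G$ is supported at the origin. To see this, group the sites into $b\times b$ blocks, with charge $\sum S_x$, interaction $\sum h_x$, and
$$G'^\mu=b^{-1}\sum\big(x_\mu S_x+G^\mu_x\big).$$
The sums run over a block, and we drop the $G_x$ that are not supported in it. For a periodic Gibbs state, the matrix $D$ of the blocked model equals that of the translation average of the state, up to $O(1/b)$. So we fix an on-site $G$ and a matrix $\mathsf Q$ such that
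$$K:=\sup_{\omega\in\mathcal G}\tfrac12\operatorname{tr}(\mathsf QD^G_\omega)<2/\pi. \tag{1}$$

We use three standard facts.

**(F1) Lieb–Robinson bound** [NSY]. Let $A$ be supported in $\Lambda_s$ and let $|t|\le r^{9/10}$. Then $\tau_tA$ is within $Cs^2\|A\|e^{-cr\log r}$ of the evolution of $A$ under the hamiltonian restricted to $\Lambda_{s+r}$. (For finite-range interactions the usual bound holds with any exponential rate; take a small multiple of $\log r$.)

**(F2) Ergodic decomposition** [BR]. The set $\mathcal G$ is compact and convex, and each element is a barycentre of extremal ones. For extremal $\omega$, averages of an even element over growing rectangles converge strongly to its expectation. Indeed the limit is central and translation invariant, so it would decompose $\omega$ if it were not a scalar.

**(F3) Relative entropy** [OP, JP]. Araki's relative entropy $\mathsf S$ is nonnegative and decreases under restriction. It satisfies Donald's identity
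$$\textstyle\sum p_i\mathsf S(\sigma_i\|\omega)=\sum p_i\mathsf S(\sigma_i\|\bar\sigma)+\mathsf S(\bar\sigma\|\omega),\qquad\bar\sigma=\sum p_i\sigma_i .$$
For a Gibbs state $\omega$ and a local unitary $U$,
$$\mathsf S\big(\omega(U^*\cdot U)\,\|\,\omega\big)=\sum_x\omega(U^*h_xU-h_x).$$

Call $A$ *almost local* if, for some $C,c>0$ and all $r\ge2$, it is within $Ce^{-cr\log r}$ of a neutral element supported in $\Lambda_r$. This class is preserved by $\partial_\mu$ and $\tau_t$, and moments of the tails of $\tau_tA$ grow polynomially in $t$.

Let $\mathcal E$ be the $*$-algebra of entire elements $A$ such that $\tau_zA$ is almost local, locally uniformly in $z\in\mathbb C$. Define
$$\tilde A=\int\gamma(t)\,\tau_tA\,dt,\qquad\gamma(t)=\pi^{-1/2}e^{-t^2}.$$
By (F1), $\tilde A\in\mathcal E$ whenever $A$ is almost local.

Let $\omega$ be a Gibbs state, with GNS vector $\Omega$ and modular operator $\Delta$. Put
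$$(A,B)=\langle\Delta^{1/4}A\Omega,\Delta^{1/4}B\Omega\rangle,\qquad\|A\|_\omega=(A,A)^{1/2}\le\|A\|,\qquad|A|_\omega=\|A\Omega\|.$$
In finite volume this is $(A,B)=\operatorname{Tr}\varrho^{1/2}A^*\varrho^{1/2}B$, with $\varrho$ the density matrix. The product is real on self-adjoint elements and invariant under $\tau_t$. For entire $A$ and $V$, the KMS condition gives
$$(A,B)=\omega\big(\tau_{i/2}(A)^*B\big),\qquad|A|_\omega=\|\tau_{-i/4}A\|_\omega,\qquad|BV|_\omega\le|B|_\omega\|\tau_{-i/2}V\|. \tag{2}$$
Left and right multiplication by $V$ are bounded for $\|\cdot\|_\omega$, by $\|\tau_{i/4}V\|$ and $\|\tau_{-i/4}V\|$ respectively. The adjoint of left multiplication by $V$ is left multiplication by $\tau_{i/2}(V)^*$. The adjoint of $\delta_V=[V,\cdot]$ is
$$\delta_V^\dagger F=\tau_{i/2}(V)^*F-F\,\tau_{-i/2}(V)^*,$$
an expression that does not involve $\omega$. Since $|\gamma(t+i/4)|\le2\gamma(t)$, the second identity in (2) yields
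$$|\tilde Z|_\omega\le2\|Z\|_\omega,\qquad\big|[\tilde Z,V]\big|_\omega\le2\int\gamma(t)\,\big\|[\tau_{t-i/4}V,Z]\big\|_\omega\,dt. \tag{3}$$

We fix a smooth radial function $\chi$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

### 5.3. The cost of a relaxed twist

For a finitely supported real function $\varphi$, with forward differences $\nabla\varphi$, let
$$\Gamma(\varphi)=\sum_x\big(\varphi(x)S_x+\nabla\varphi(x)\cdot G_x\big).$$
Then $\omega(i[\tilde\Gamma,A])=(J(\varphi),A)$, where
$$J(\varphi)=i(\tau_{i/2}-\tau_{-i/2})\tilde\Gamma=-\int_{-1/2}^{1/2}\tau_{is}\big(i[H,\tilde\Gamma]\big)\,ds .$$
Since $h$ is neutral, $[H,\Gamma(\varphi)]$ involves only differences of $\varphi$. Telescoping along lattice paths gives
$$J(\varphi)=\sum_x\nabla\varphi(x)\cdot j_x,$$
with $j^1,j^2\in\mathcal E$ self-adjoint.

A *corrector* is a self-adjoint finite sum $g=\sum_i\delta_{V_i}^\dagger F_i$ with $V_i,F_i\in\mathcal E$. It satisfies
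$$(g,A)=\omega(\mathcal D^gA),\qquad\mathcal D^gA=\sum_i\tau_{i/2}(F_i)^*[V_i,A].$$
So a corrector is almost orthogonal to all distant operators. In particular $\langle\!\langle g,A\rangle\!\rangle=\sum_x(g,A_x)$ converges absolutely for $A\in\mathcal E$.

Given a pair of correctors $g=(g^1,g^2)$, put $y=j-g$ and
$$W(\varphi)=\sum_x\nabla\varphi(x)\cdot y_x,\qquad\mathcal D_\varphi=i[\tilde\Gamma(\varphi),\cdot]-\sum_{x,\mu}\nabla_\mu\varphi(x)\,\mathcal D^{g^\mu_x}.$$
Then $(W(\varphi),A)=\omega(\mathcal D_\varphi A)$.

Let $\varphi=\psi(\cdot/R)$ with $\psi\in C_c^\infty$. Expanding $\varphi$ to first order around each site, and using that $y$ is neutral, we get
$$\mathcal D_\varphi W(\varphi)=\sum_{x,\mu,\nu}\nabla_\mu\varphi(x)\nabla_\nu\varphi(x)\,\kappa_x^{\mu\nu}+O(1/R), \tag{4}$$
where
$$\kappa^{\mu\nu}=\int\gamma(t)\,\tau_t\partial_\mu\tau_{-t}y^\nu\,dt-\sum_x\mathcal D^{g^\mu_x}y^\nu .$$
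The error is in operator norm, and (4) remains valid after applying $\tau_{i/4}$ to its terms.

For $\omega\in\mathcal G$ it follows that $\|W(\varphi)\|_\omega^2\to\int\nabla\psi\cdot\omega(\kappa)\nabla\psi$. Hence the symmetric part of the real matrix $\omega(\kappa)$ is positive semidefinite. Its trace is
$$\Phi_\omega(g)=\sum_\mu\omega(\partial_\mu\tilde y^\mu)-\langle\!\langle g,y\rangle\!\rangle\ \ge0, \tag{5}$$
where the brackets of pairs are summed over the two components. Taking $\psi=\chi$ and expanding the square, we find for every pair of correctors $u$ that
$$\Phi_\omega(g+u)=\Phi_\omega(g)-2\langle\!\langle u,y\rangle\!\rangle+\langle\!\langle u,u\rangle\!\rangle. \tag{6}$$
Thus $\Phi_\omega(g)$ is convex in $g$. It is affine and continuous in $\omega$.

**Proposition 5.2.** *Under (1), $\inf_g\sup_{\omega\in\mathcal G}\Phi_\omega(g)=0$.*

We first show that this implies the theorem.

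### 5.4. Proof of Theorem 5.1, given Proposition 5.2

Fix $\varepsilon>0$ and choose $g$ with $\sup_{\mathcal G}\Phi_\omega(g)\le\varepsilon$. Then
$$p\cdot\omega(\kappa)p\le\varepsilon|p|^2\qquad\text{for all }\omega\in\mathcal G. \tag{7}$$

Now let $\omega$ be any Gibbs state. Let $A$ have charge $q\neq0$, let $B$ be supported outside $\Lambda_r$ with $\|B\|\le1$, and set $O=AB$. Let $r_k=8^k\sqrt r$ for $1\le k\le n$, where $n$ is the largest integer with $4r_n\le r$. Define
$$\varphi_k=\chi(\cdot/r_k),\qquad W_k=W(\varphi_k),\qquad\Xi_k=W_k\cdots W_1,\qquad\Xi_0=1 .$$
The $\Xi_k$ and their imaginary-time translates have norm at most $e^{C\log^2r}$. All tails below are $O(e^{-c\sqrt r\log r})$. We write $\simeq$ for equality up to $e^{-\sqrt r}$.

The operator $\Xi=\Xi_{k-1}$ is neutral and is localized well inside the region where $\varphi_k=1$. It therefore almost commutes with $\tau_z\tilde\Gamma(\varphi_k)$, and with the $\tau_zV_i$ translated to the support of $\nabla\varphi_k$. The formulas for adjoints give
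$$(\Xi,i[\tilde\Gamma,X])=\big(J\,\Xi-i[\tau_{i/2}\tilde\Gamma,\Xi],X\big),\qquad(\Xi,\mathcal D^gX)=\sum_i\big(\delta_{V_i}^\dagger(F_i\Xi),X\big).$$
Consequently
$$(\Xi_k,X)\simeq(\Xi_{k-1},\mathcal D_{\varphi_k}X)\qquad\text{for }X=O\text{ and }X=\Xi_k. \tag{8}$$
Since $\mathcal D_{\varphi_k}O\simeq iqO$ and $|q|\ge1$, iterating (8) gives
$$|\omega(O)|\le\|A\|\,\|\Xi_n\|_\omega+ne^{-\sqrt r}. \tag{9}$$

Next take $X=\Xi_k$ in (8), and put $\Xi'=\tau_{i/4}\Xi_{k-1}$. Then
$$\|\Xi_k\|_\omega^2\simeq\big(\Xi_{k-1},(\mathcal D_{\varphi_k}W_k)\,\Xi_{k-1}\big)=\|\Xi_{k-1}\|_\omega^2\ \sigma\big(\tau_{i/4}\mathcal D_{\varphi_k}W_k\big),$$
where $\sigma=\omega(\Xi'^*\cdot\,\Xi')/\omega(\Xi'^*\Xi')$ is a state.

Suppose that $\|\Xi_{k-1}\|_\omega^2\ge e^{-r^{1/4}}$. Let $X,V$ be Gaussian smoothings of fixed local operators, of any charge and parity. For $|x|\ge r_k/2$, their translates almost commute with $\Xi'$. The KMS condition for $\omega$ then gives
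$$\sigma(X_x\,\tau_iV_x)-\sigma(V_xX_x)\to0\qquad(r\to\infty),$$
uniformly in $\omega$, $k$ and $x$.

Average the translates of $\sigma$ over a box of side $b$ in this region, and let $r\to\infty$ and then $b\to\infty$. Every limit point belongs to $\mathcal G$. By compactness, (4) and (7),
$$\operatorname{Re}\sigma(\tau_{i/4}\mathcal D_{\varphi_k}W_k)\le\varepsilon\int|\nabla\chi|^2+o(1),$$
again uniformly.

If instead $\|\Xi_{k-1}\|_\omega^2<e^{-r^{1/4}}$, we use $\|\tau_{i/4}W_k\|\le Cr$. In both cases, for large $r$,
$$\|\Xi_k\|_\omega^2\le C_0\varepsilon\,\|\Xi_{k-1}\|_\omega^2+e^{-r^{1/5}},$$
with $C_0$ depending only on $\chi$. Since $n\ge\frac12\log_8r-2$ and $\varepsilon$ is arbitrary, (9) decays faster than any power of $r$. ∎

The rest of this section proves Proposition 5.2.

### 5.5. Random vortices

Let $\theta(x)=\arg(\mathsf Q^{1/2}x)$. A change of variables and (1) give
$$\tfrac12\int_{r<|x|<r'}\nabla\theta\cdot D^G_\omega\nabla\theta\le\pi K\log(r'/r). \tag{10}$$

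Fix an integer $M\ge2$, and let $L_k=(200M)^k$. For $1\le k\le n$, choose independent *digits* $d_k^+,d_k^-$ uniformly in $100L_{k-1}\{0,\dots,M-1\}^2$. Note that $|d_k^\pm|\le L_k$. Set
$$z_n^-=(\tfrac12,\tfrac12),\qquad z_n^+=z_n^-+20L_ne_1,\qquad z_{k-1}^\pm=z_k^\pm+d_k^\pm .$$
The following $\mathbb R/2\pi\mathbb Z$-valued function moves a vortex from $z_k^\pm$ to $z_{k-1}^\pm$:
$$\phi_k^\pm(x)=\chi\Big(\frac{x-z_k^\pm}{2L_k}\Big)\big(\theta(x-z_{k-1}^\pm)-\theta(x-z_k^\pm)\big).$$
In the cutoff region we use the branch of the difference that vanishes at infinity.

Fix also a compactly supported $\mathbb R/2\pi\mathbb Z$-valued function $\Psi$, smooth away from $0$ and $20e_1$. We require that it equal $-\theta(x)$ for $|x|\le5$, and $\theta(x-20e_1)$ for $|x-20e_1|\le5$. Define
$$\phi=\Psi\big((x-z_n^-)/L_n\big)+\sum_{k=1}^n(\phi_k^+-\phi_k^-).$$

The sum telescopes. If the terms of level below $k$ are omitted, then $\phi=\pm\theta(x-z_{k-1}^\pm)$ for $|x-z_k^\pm|\le2L_k$. The omitted terms are supported in $|x-z_{k-1}^\pm|\le4L_{k-1}$. So $\phi$ is singular only at the two cores $z_0^\pm$.

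Let $a_\mu(x)$ be the integral of $d\phi$ along the edge from $x$ to $x+e_\mu$. Let $\ell(x)$ be $1$ plus the distance from $x$ to the cores. With constants independent of $M$ and $n$,
$$|a|\le C/\ell,\qquad|\nabla a|\le C/\ell^2,\qquad a=d\phi+O(\ell^{-2}). \tag{11}$$

Since $S$ has integer spectrum, we may define
$$\mathsf U=\exp\Big(\pm i\sum_x\big(\phi(x)S_x+a(x)\cdot G_x\big)\Big),\qquad\sigma=\omega(\mathsf U^*\cdot\mathsf U).$$
This unitary is a finite product of neutral on-site unitaries.

**Lemma 5.3.** *For each $\omega\in\mathcal G$ and each $n$, one choice of the overall sign gives*
$$\mathbb E\,\mathsf S(\sigma\|\omega)\le n\big(2\pi K\log(200M)+C\big)+C,$$
*with $C$ independent of $M$, $n$ and $\omega$.*

*Proof.* Away from the cores, lift $\phi$ near $x$ and subtract the constant $\phi(x)$, which is allowed because $h$ is neutral. By (11), $\mathsf U^*h_x\mathsf U-h_x$ is the sum of a term that is odd in the overall sign, of $\frac12((a(x)\cdot\partial)^2h)_x$, and of $O(\ell^{-3})$. Average over the sign and use (F3). The result is $\frac12\int d\phi\cdot D^G_\omega\,d\phi+O(1)$, the integral excluding unit discs around the cores.

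For each level and each end, the region where $\phi=\pm\theta(x-z^\pm_{k-1})$ contributes at most $\pi K\log(200M)+C$, by (10). Each cutoff region contributes $O(1)$, and so does the outer region. ∎

We now describe the unitaries that occur when two values of a digit are compared. Fix a level $k\ge20$ and all digits above it, and set $R=R_k=10L_{k-1}$. Write $w=(d_k^+,d_k^-)$, and write $f^\pm$ for the lower digits at the two ends. The unitary is $\mathsf U(w,f^+,f^-)$. A symbol $\circ$ in place of $f^\pm$ means that the corresponding terms of $\phi$ are omitted, and $\mathsf U(w)=\mathsf U(w,\circ,\circ)$.

Let $w\ne w'$. Say that they differ at the $+$ end; the other case is symmetric. Translate so that $z_{k-1}^+(w)=(\frac12,\frac12)$. Define $U$ and $X$ by
$$\mathsf U(w')^*\mathsf U(w,f^+,f^-)=U^*\,\mathsf U(w')^*\mathsf U(w,\circ,f^-),\qquad X=\mathsf U(w')^*\mathsf U(w',f^+,f^-). \tag{12}$$

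The unitary $X$ is supported in two boxes of side $R$, both outside $\Lambda_{9R}$. The unitary $U$ is supported in $\Lambda_{R/2}$. It depends only on $f^+$, on the difference of the $+$ digits of $w$ and $w'$, and on the sign. Let $\mathcal U_R$ be the set of all such $U$, for both ends and both signs. Its cardinality is polynomial in $R$.

Up to a sign, the gauge function of $U$ is $\sum_{j<k}\phi_j^+$. Let $a_U$ be its field of edge integrals, and let $\bar f=\sum_{j<k}d_j^+$. Then $a_U$ obeys the first two bounds in (11), with cores near $0$ and $\bar f$. Summing along a row or a column gives $\pm2\pi$ if it separates the cores, and $0$ otherwise. Hence
$$\sum_x|a_U(x)|\le CR,\qquad\sum_xa_U(x)=\pm2\pi\bar f^{\perp}, \tag{13}$$
with a sign that does not depend on $f^+$.

The factor of $U$ at $x$ is a rotation generated by $S_x$ times $1+ia_U(x)\cdot G_x+O(\ell^{-2})$. For almost local $A$, truncate $A_x$ at radius $\ell(x)^{1/100}$ and expand to first order. The error is $O(\ell(x)^{-3/2})$, and so
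$$\sum_{x\in\Lambda_R}(U^*A_xU-A_x)=-\sum_xa_U(x)\cdot(\partial A)_x+O(R^{1/2}). \tag{14}$$
The same expansion gives $\|[H,U]\|\le CR$ and $\|[H,X]\|\le CR$.

### 5.6. A corrector at scale $R$

We first replace $U$ and $X$ by entire elements. Let $\zeta_0$ be a real function with integral one whose Fourier transform is smooth and supported in $[-1,1]$. Put
$$E=R(\log R)^{1/2},\qquad t_R=e^{R(\log R)^{3/4}},\qquad\zeta(t)=E\zeta_0(Et)e^{-t^2},\qquad U^\flat=\int\zeta(t)\,\tau_tU\,dt,$$
and define $X^\flat$ in the same way. The following properties hold.

- We have $\|U^\flat-U\|\le CR/E\to0$, and likewise for $X$.
- For $|\operatorname{Im}z|\le1$, we have $|\zeta(t-z)|\le e^{CE}e^{-(t-\operatorname{Re}z)^2}$. So $\tau_zU^\flat$, $\tau_zX^\flat$ and their $z$-derivatives have norm at most $t_R^{o(1)}$.
- If also $|\operatorname{Re}z|\le R^{2/3}$ and $r\ge R/8$, then by (F1) $\tau_zU^\flat$ is within $e^{-cr\log r}$ of an even operator supported in $\Lambda_{R/2+r}$. These tails are smaller than any fixed power of $1/t_R$.

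Let $t$ run over the multiples of $1/t_R$ in $[-R^{2/3},R^{2/3}]$, and let $\nu_t$ be the integral of $\gamma$ over $[t,t+1/t_R]$. Define
$$\mathcal L=\sum_{U\in\mathcal U_R}\sum_t\nu_t\big(\delta_V^\dagger\delta_V+\delta_{V^*}^\dagger\delta_{V^*}\big),\quad V=\tau_{t-i/4}U^\flat,\qquad P=(1-\mathcal L/t_R)^{\lceil t_R^2\rceil}.$$
These maps commute with $*$ and do not depend on the state. For every Gibbs state and large $R$, they are self-adjoint for $(\cdot,\cdot)$, with $0\le\mathcal L\le t_R^{o(1)}$ and $0\le P\le1$. For any bounded map $\mathcal K$ on this Hilbert space,
$$P\mathcal LP\le1/t_R,\qquad\|(1-P)A\|_\omega\le2t_R\|\mathcal LA\|_\omega,\qquad\|[P,\mathcal K]\|\le2t_R\|[\mathcal L,\mathcal K]\|. \tag{15}$$

From now on, $y$ is a single self-adjoint element of $\mathcal E$. Set
$$Y=\sum_{x\in\Lambda_R}y_x,\qquad Z=PY,\qquad u_R=Y-Z .$$
Then $u_R$ is a corrector, because $1-P$ is $\mathcal L$ times a polynomial in $\mathcal L$.

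**Lemma 5.4.** *Let $\omega\in\mathcal G$ and let $R$ be large.*

*(a) For all $U$ and $X$ as in (12), $|[\tilde Z,U^\flat]|_\omega\le t_R^{-1/3}$ and $|[\tilde Z,X^\flat]|_\omega\le t_R^{-1/3}$.*

*(b) With an absolute constant $C_1$,*
$$\langle\!\langle u_R,y\rangle\!\rangle\ge\|u_R\|_\omega^2-o(1),\qquad\langle\!\langle u_R,u_R\rangle\!\rangle\le C_1R^2\|u_R\|_\omega^2+o(1).$$

*Proof.* (a) Comparing the integral with its Riemann sum, and using (15),
$$\int\gamma(t)\big\|[\tau_{t-i/4}U^\flat,Z]\big\|_\omega^2\,dt\le2(Z,\mathcal LZ)+t_R^{-1}\|Z\|_\omega^2\le Ct_R^{-1}R^4 .$$
The first claim follows from (3).

For the second, let $V'=\tau_{t-i/4}X^\flat$. The range $|t|>R^{2/3}$ in (3) is negligible. Otherwise write
$$\delta_{V'}Z=P\delta_{V'}Y+[\delta_{V'},P]Y .$$
Since $X$ is supported outside $\Lambda_{9R}$, (F1) bounds both $\|\delta_{V'}Y\|$ and $\|[\delta_{V'},\mathcal L]\|$ by $e^{-cR\log R}$. Now apply (15).

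(b) Since $0\le P\le1$, we have $(u_R,Y)\ge\|u_R\|_\omega^2$. For $x\notin\Lambda_R$, we have $(u_R,y_x)=(Y,(1-P)y_x)$. By (15) this is at most $t_R^2e^{-c|x|\log|x|}$ in modulus, and the sum over $x$ is $o(1)$.

In $\langle\!\langle u_R,u_R\rangle\!\rangle$, bound the terms with $x\in\Lambda_{4R}$ by Cauchy–Schwarz. For the other terms let $P'$ be the translate of $P$ by $x$. Then
$$\big(u_R,(u_R)_x\big)=\big((1-P)(1-P')Y+[P',P]Y,\ Y_x\big).$$
By (15) this is at most $t_R^3e^{-c|x|\log|x|}$ in modulus, and the sum is again $o(1)$. ∎

### 5.7. Locating a vortex

Let $\omega\in\mathcal G$ be extremal, and let $v=\omega(\partial\tilde y)\in\mathbb R^2$. This vector is the response of $\tilde y$ to a uniform twist. The next lemma says that if $u_R$ is small compared with this response, then the digits at level $k$ can be distinguished.

Let $\sigma_w$ be the average of $\sigma$ over the digits below level $k$, and put $\eta=M^{-16}$.

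**Lemma 5.5.** *There is $c_0>0$, independent of $y$ and $\omega$, with the following property. Suppose that $v\ne0$, that $k$ is large depending on $y$ and $\omega$, and that*
$$\|u_{R_k}\|_\omega\le c_0|v|R_k .$$
*Then for all $n\ge k$, all higher digits, and all $w\ne w'$, there is a projection $P_{ww'}$ in the von Neumann algebra of $\omega$ such that*
$$\sigma_w(P_{ww'})\ge1-\eta,\qquad\sigma_{w'}(P_{ww'})\le\eta .$$

*Proof.* We work in the coordinates of (12).

*Step 1: $U$ shifts $\tilde u_R$.* Apply (14) to $\tau_{-t}\tilde y$ in the identity $[\tilde Y,\tau_tU]=\tau_t[\tau_{-t}\tilde Y,U]$, and integrate against $\zeta$. The function $\zeta$ concentrates at $t=0$, where $\tau_t\partial\tau_{-t}\tilde y$ is norm continuous. We obtain, in norm,
$$[\tilde Y,U^\flat]=-U^\flat\sum_xa_U(x)\cdot(\partial\tilde y)_x+o(R).$$
Put $b_U=-v\cdot\sum_xa_U(x)$. Since $\tilde u_R=\tilde Y-\tilde Z$,
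$$(\tilde u_R-b_U)U^\flat=U^\flat\tilde u_R-U^\flat\sum_xa_U(x)\cdot\big((\partial\tilde y)_x-v\big)-[\tilde Z,U^\flat]+o(R). \tag{16}$$

*Step 2: the test.* Partition $\Lambda_R$ into $m^2$ nearly equal rectangles $I$. Let $\xi_I^\mu$ be the average of $(\partial_\mu\tilde y)_x-v_\mu$ over $I$. For a constant $\lambda>0$ to be chosen, define
$$N=\tilde u_R^2+R^2\sum_{I,\mu}(\xi_I^\mu)^2+\sum_{U\in\mathcal U_R}[\tilde Z,U^\flat]^*[\tilde Z,U^\flat],\qquad\Pi=\mathbb 1\{N\le\lambda^2|v|^2R^2\}.$$

By (11), $a_U$ differs from its averages over the rectangles by at most $CR(\log m)/m$ in $\ell^1$. Choose $m$, depending on $y$, $v$ and $\lambda$, so that this difference contributes at most $\lambda|v|R$ to (16). On a unit vector $\psi'$ in the range of $\Pi$, each of the operators $\tilde u_R$, $R\xi_I^\mu$ and $[\tilde Z,U^\flat]$ has size at most $\lambda|v|R$. With (13), we get for large $R$
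$$\|(\tilde u_R-b_U)U^\flat\psi'\|\le C_2\lambda|v|R,$$
where $C_2$ is independent of $y$ and $\omega$.

Let $\epsilon=(200M)^{-18}$ and $\Pi_U=\mathbb 1\{|\tilde u_R-b_U|\le\epsilon|v|R\}$. Then $\|(1-\Pi_U)U\Pi\|\le C_2\lambda/\epsilon+o(1)$. So for every unit vector $\psi$,
$$\|\Pi U^*\psi\|\le\|\Pi_U\psi\|+C_2\lambda/\epsilon+o(1). \tag{17}$$

*Step 3: the test fails under $w$.* By (13), $b_U=\pm2\pi v\cdot\bar f^\perp$. One coordinate of $\bar f$ enters this expression with a coefficient of modulus at least $\sqrt2\pi|v|$. Condition on everything except the top 18 digits of that coordinate. Then $b_U$ takes $M^{18}$ equally likely values, separated by more than $2\epsilon|v|R$.

The $\Pi_U$ are spectral projections of one and the same operator. Therefore $\mathbb E_{f^+}\Pi_U\le M^{-18}\le\eta/4$. Choose $\lambda$ with $C_2\lambda/\epsilon\le\sqrt\eta/4$. Apply (17) to $\psi=\mathsf U(w')^*\mathsf U(w,\circ,f^-)\Omega$, which does not depend on $f^+$. By (12), for large $R$,
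$$\sigma_w\big(\mathsf U(w')\,\Pi\,\mathsf U(w')^*\big)=\mathbb E\|\Pi U^*\psi\|^2\le\eta .$$

*Step 4: the test passes under $w'$.* We estimate the three terms of $N$ in the vector $X^\flat\Omega$.

- The commutator $[\tilde Y,X^\flat]$ is $o(1)$ in norm. So (3) and Lemma 5.4(a) give $|\tilde u_RX^\flat|_\omega\le C\|u_R\|_\omega+o(1)$.
- The $\xi_I^\mu$ are bounded and almost commute with $X$. So (F2) gives $|\xi_I^\mu X^\flat|_\omega=o(1)$.
- By (2) and Lemma 5.4(a), $|[\tilde Z,U^\flat]X^\flat|_\omega\le t_R^{-1/3+o(1)}$, and $\mathcal U_R$ has polynomial size.

Chebyshev's inequality now yields
$$\|(1-\Pi)X\Omega\|\le\frac{C\|u_R\|_\omega}{\lambda|v|R}+o(1)\le\frac{Cc_0}\lambda+o(1).$$
For small $c_0$ and large $R$ this is at most $\sqrt\eta$, uniformly in $X$. The projection $P_{ww'}=\mathsf U(w')(1-\Pi)\mathsf U(w')^*$ has the required properties. ∎

We now compare information with energy. This is the only place where (1) is used.

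**Lemma 5.6.** *One can choose $M$ and $\alpha>0$, independently of $y$ and of the extremal state $\omega\in\mathcal G$, so that*
$$\liminf_{n\to\infty}\frac1n\sum_{k=20}^n\frac{\|u_{R_k}\|_\omega^2}{R_k^2}\ge\alpha\,c_0^2\,|\omega(\partial\tilde y)|^2 .$$

*Proof.* We may assume $v\ne0$. Call a level *good* if Lemma 5.5 applies to it. At a good level there are $m=M^4$ values of $w$, and $\eta=m^{-4}$. Let
$$\Pi_w=\mathbb 1\Big\{\sum_{w'\ne w}(1-P_{ww'})\le\sqrt\eta\Big\}.$$
Markov's inequality gives $\sigma_w(\Pi_w)\ge1-1/m$. For $w'\ne w$ we have $\|(1-P_{ww'})\Pi_w\|^2\le\sqrt\eta$, and so
$$\sigma_{w'}(\Pi_w)\le2\eta+2\sqrt\eta\le1/m .$$
The average $\bar\sigma$ of the $\sigma_w$ therefore satisfies $\bar\sigma(\Pi_w)\le2/m$. Restricting to the algebra generated by $\Pi_w$,
$$\mathsf S(\sigma_w\|\bar\sigma)\ge(1-\tfrac1m)\log\tfrac m2-\log2\ge4\log M-3 .$$

Apply Donald's identity once at each level, and drop the terms of the levels that are not good. If $n_{\rm g}$ of the first $n$ levels are good, Lemma 5.3 gives
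$$n_{\rm g}\,(4\log M-3)\le\mathbb E\,\mathsf S(\sigma\|\omega)\le n\big(2\pi K\log(200M)+C\big)+C .$$
By (1), $2\pi K<4$. So for $M$ large there is $\alpha>0$ such that $\limsup n_{\rm g}/n\le1-\alpha$. At all but finitely many of the other levels, $\|u_{R_k}\|_\omega>c_0|v|R_k$. ∎

### 5.8. Proof of Proposition 5.2

By the minimax theorem [Fan], it suffices to show that $\Phi_*:=\inf_g\Phi_\omega(g)$ vanishes for each $\omega\in\mathcal G$. Suppose that $\Phi_*>0$.

Given $\varepsilon>0$, choose $g$ with $\Phi_\omega(g)\le\Phi_*+\varepsilon$, and replace it by its optimal real multiple. Then $\langle\!\langle g,j-g\rangle\!\rangle=0$ by (6). By (5), one component $y$ of $j-g$ satisfies
$$|\omega(\partial\tilde y)|\ge\Phi_*/2 .$$

Add the corrector $u_R/(C_1R^2)$ to that component of $g$. This cannot lower $\Phi_\omega$ by more than $\varepsilon$. So (6) and Lemma 5.4(b) give
$$\|u_R\|_\omega^2/R^2\le C_1\varepsilon+o(1).$$

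The operators $u_R$ do not depend on the state, and $\|u_R\|_\omega^2$ is affine and continuous in $\omega$ by (2). Write $\omega=\int\omega'\,\pi(d\omega')$ with $\omega'$ extremal. Lemma 5.6, Fatou's lemma and Jensen's inequality yield
$$C_1\varepsilon\ge\alpha c_0^2\int|\omega'(\partial\tilde y)|^2\,\pi(d\omega')\ge\tfrac14\alpha c_0^2\,\Phi_*^2 .$$
The constants $C_1$, $\alpha$ and $c_0$ do not depend on $y$, hence not on $\varepsilon$. This is a contradiction for small $\varepsilon$. Proposition 5.2 and Theorem 5.1 are proved. ∎

## 6. Applications to the explicit models

In all three cases we take $G=0$ and $\mathsf Q=1$. Terms of the hamiltonian that commute with every $S_x$ do not contribute to $D^0_\omega$.

*Proof of Theorem 2.1.* Take $S=\mathcal S^3_0+s$, so that $\mathcal S_0^\pm$ has charge $\pm1$. The matrix $D^0_\omega$ is diagonal, with entries $J\omega(k_{0e_\mu})$. This gives the first claim.

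For $s=\frac12$, let $\vec{\mathcal T}$ be the total spin of the four neighbours of the origin. Then
$$\sum_{y\sim0}k_{0y}=\tfrac12(\mathcal S_0^+\mathcal T^-+\mathcal S_0^-\mathcal T^+).$$
The norm of this operator is $\frac12\|\mathcal T^+\|=\frac12\sqrt6$. By translation invariance, $\Upsilon\le|J|\sqrt6/8$. ∎

*Proof of Theorem 3.1.* Take $S=n_{\uparrow,0}$. For $\omega\in\mathcal G$, the up spins have a momentum distribution $\hat n$ with $0\le\hat n\le1$ and mean at most $\rho$. Then
$$\tfrac12\operatorname{tr}D^0_\omega=t\int(\cos k_1+\cos k_2)\,\hat n(k)\,\frac{dk}{(2\pi)^2}.$$
This is at most $2|t|\rho$. It is also at most $|t|$ times the mean of the positive part of $\cos k_1+\cos k_2$, which is $4/\pi^2$. Hence $\Upsilon\le|t|\min(4/\pi^2,2\rho)$, and Theorem 5.1 applies. ∎

*Proof of Theorem 4.1.* Take $S=n_0$. The exchange term commutes with every $n_x$. The hopping operator of a bond $\langle x,y\rangle$ has norm one, and it vanishes unless exactly one of the two sites is empty. Both it and its negative are therefore bounded above by $(1-n_x)+(1-n_y)$. Hence $\Upsilon\le2|t|\delta$, and Theorem 5.1 applies. ∎
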